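\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\allowdisplaybreaks[2]

\begin{document}

\title[How Often Can Ergodic Averages Fluctuate?]{How Often Can Multiple Ergodic Averages Fluctuate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polynomial nilpotent averages of Walsh's ergodic theorem have only polynomially many $\epsilon$-fluctuations in norm, and that for any number $d$ of commuting transformations the averages at almost every point have at most $(\epsilon^{-1}\log\log M)^{O_d(1)}$ fluctuations up to time $M$.
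\end{abstract}

\maketitle

\section{Introduction}

Multiple ergodic averages are a standard test of how much finite information can be drawn from a qualitative convergence theorem. Let $T_1,\ldots,T_l$ generate a nilpotent group $G$ of measure-preserving transformations of a probability space $(X,\mu)$. Let $p_{i,j}$ be integer-valued polynomials, let $f_1,\ldots,f_d$ be functions bounded by $1$, and put
\begin{equation}\label{eq:walsh}
A_N(x)=\frac1N\sum_{n=1}^N\prod_{i=1}^d f_i(g_i(n)x),\qquad g_i(n)=T_1^{p_{i,1}(n)}\cdots T_l^{p_{i,l}(n)}.
\end{equation}
Tao \cite{Tao} proved that these averages converge in $L^2$ when $g_i(n)=T_i^n$ and the $T_i$ commute. Walsh \cite{Walsh} proved that they always do. There is no uniform rate of convergence, but one can obtain a finite statement in three steps.
\begin{itemize}
\item An ultraproduct of such systems, with its Loeb measure, is a system of the same kind, so its averages converge.
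\item Translated back to the original systems \cite{AI,Towsner}, this becomes \emph{uniform metastability}: for each $\epsilon$ and $F$ there is an $E$, the same for all the systems, such that $A_N$ varies by less than $\epsilon$ on some interval $[m,F(m)]$ with $m\leq E$.
\item To find a value for $E$ one returns to the proof. The arguments of Tao and Walsh give values defined by deeply nested recursions.
\end{itemize}

Towsner's analysis \cite{Towsner} shows that the second step is an equivalence, so convergence in the ultraproduct has nothing further to tell us. For a single transformation, however, much more is true. Say that a sequence $a_N$ in a normed space has $K$ \emph{$\epsilon$-fluctuations} if there are
\[N_1<N'_1\leq N_2<N'_2\leq\cdots\leq N_K<N'_K\]
with $\|a_{N'_k}-a_{N_k}\|\geq\epsilon$ for every $k$. Ordinary ergodic averages have $O(\epsilon^{-2})$ fluctuations in $L^2$ \cite{JOR}. This leads to the following question, which Avigad and Rute \cite{AR} raised for the norm fluctuations of multiple averages.

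\begin{quote}
How many $\epsilon$-fluctuations can the averages $A_N$ have, in norm or at a typical point?
\end{quote}

In norm, we give a polynomial bound in the full generality of \eqref{eq:walsh}.

\begin{theorem}\label{thm:norm}
For all $d,s,D$ there is a $c$ with the following property. If $G$ has nilpotency class at most $s$ and the $p_{i,j}$ have degree at most $D$, then for all $N_1\leq N'_1\leq\cdots\leq N_K\leq N'_K$,
\[\sum_{k=1}^K\|A_{N'_k}-A_{N_k}\|_{L^1}\leq 7K^{1-2^{-c}}.\]
In particular, the number of $\epsilon$-fluctuations is at most $(7/\epsilon)^{2^c}$ in $L^1$ and at most $(14/\epsilon^2)^{2^c}$ in $L^2$.
\end{theorem}

The pointwise question is harder. Let $J_\epsilon^M(x)$ be the largest number of $\epsilon$-fluctuations of $A_1(x),\ldots,A_M(x)$. Trivially $J^M_\epsilon=O(\epsilon^{-1}\log M)$. The conjecture that the averages converge almost everywhere (see \cite{BL}) says that $J^M_\epsilon(x)$ stays bounded as $M\to\infty$. For commuting transformations we come within a power of $\log\log M$ of this.

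\begin{theorem}\label{thm:point}
There is an absolute constant $C$ with the following property. Let $d\geq1$, and let $g_i(n)=T_i^n$ where $T_1,\ldots,T_d$ commute. Then for $0<\epsilon\leq 1$, $M\geq16$ and $t\geq\log\log M$,
\[\mu\bigl\{x\mid J^M_\epsilon(x)>(Ct/\epsilon)^{2^{d+1}}\bigr\}\leq e^{-t}.\]
\end{theorem}

This includes Furstenberg's averages $\frac1N\sum_n f_1(T^nx)\cdots f_d(T^{dn}x)$. It does not prove that they converge almost everywhere.

Towsner \cite{TowsnerJumps} used nonstandard methods to bound the norm fluctuations of nonconventional averages by some function of $\epsilon$. Polynomial bounds have come from harmonic analysis. Durcik, Kova\v{c}, \v{S}kreb and Thiele \cite{DKST} treated two commuting transformations, and Durcik, Slav\'ikov\'a and Thiele \cite{DST} treated three. Van Doorn, Durcik, Roos, Slav\'ikov\'a and Thiele \cite{DDRST} have announced the case of any number.\footnote{We know this last work only from its announcement. These results have better exponents than ours, and we claim no novelty for Theorem \ref{thm:norm} when the iterates are linear and the transformations commute.} For special families of polynomial iterates the circle method gives much stronger, pointwise, estimates \cite{KMT,KMPWW}. We know of no earlier polynomial bound that covers all polynomial iterates, even when $G$ is abelian.

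Almost everywhere convergence is known for two powers of one transformation \cite{Bourgain}, with fluctuation bounds in \cite{DOP}. It is also known under structural assumptions such as distality \cite{HSY}. For two commuting transformations, the estimate of \cite{DKST} and the Rademacher--Menshov argument already bound the mean of $J^M_\epsilon$ by a power of $\log\log M$. For arbitrary $d$ and arbitrary systems, the best earlier bound we know is the one implied by norm estimates, which is $O_\epsilon((\log M)^{1-\eta})$ for a small $\eta=\eta(d)>0$.

The proofs, in Section \ref{sec:main}, are elementary. The operation that simplifies a family of polynomial sequences is Walsh's. Replacing a function by a dual function through the Cauchy--Schwarz inequality is a device familiar from the work of Peluse and Prendiville \cite{PP}. Exponents that halve with each application of that inequality appear in \cite{DKT}. We apply the inequality once to the dual functions of \emph{all the scales together}, which removes the need for Walsh's decomposition theorem. For Theorem \ref{thm:point} we then make the same induction work against very uneven weights. Section \ref{sec:applications} derives explicit rates of metastability, variation estimates, and cancellation in singular sums.

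\section{Notation}

Transformations are invertible and measure-preserving. Functions on $X$ are measurable and real-valued.\footnote{Complex-valued functions can be split into real and imaginary parts, at the cost of constants depending on $d$.} A function is \emph{$1$-bounded} if $|f|\leq1$. Integrals are taken with respect to $\mu$, and constants implied by $O(\cdot)$ without a subscript are absolute.

We write $\chi_N$ for the function on $\mathbb{Z}$ equal to $1/N$ on $[1,N]$ and to $0$ elsewhere. For $N\leq N'$,
\begin{equation}\label{eq:chi}
\|\chi_{N'}-\chi_N\|_{\ell^1}=\frac{2(N'-N)}{N'},\qquad \|\chi_N(\cdot+n)-\chi_N\|_{\ell^1}\leq\frac{2|n|}{N}.
\end{equation}

We use two standard results.

\begin{theorem}[Maximal Ergodic Theorem]
Let $S$ be a transformation, let $\nu\geq0$ be integrable, and let $\nu^*=\sup_N\frac1N\sum_{m=1}^N\nu\circ S^m$. Then $\mu\{\nu^*>\lambda\}\leq\lambda^{-1}\int\nu$ for all $\lambda>0$.
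\end{theorem}

A \emph{filtration} is a chain of groups $H_0\supseteq H_1\supseteq\cdots$, eventually trivial, with $[H_i,H_j]\subseteq H_{i+j}$. For $g:\mathbb{Z}\to H_0$, let $\partial_mg(n)=g(n+m)g(n)^{-1}$. We call $g$ \emph{polynomial} for the filtration if every $i$-fold derivative $\partial_{m_1}\cdots\partial_{m_i}g$ takes its values in $H_i$, for every $i\geq0$.

\begin{theorem}[Lazard--Leibman; see {\cite[Appendix B]{GTZ}}]\label{thm:LL}
The polynomial sequences for a filtration form a group under pointwise multiplication.
\end{theorem}

\section{Motivating Examples}

The following sketches are not used later, but they show where the proofs come from. In the first two, $\psi_k=\chi_{N'_k}-\chi_{N_k}$, the function $h_k$ is the sign of $A_{N'_k}-A_{N_k}$, and each scale is much larger than the one before.

\begin{example}[One transformation]\label{ex:one}
Let $d=1$ and $g_1(n)=T^n$. Moving the average from $f_1$ to $h_k$ gives
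\[\|A_{N'_k}-A_{N_k}\|_{L^1}=\int f_1u_k,\qquad u_k=\sum_m\psi_k(m)\,h_k\circ T^{-m}.\]
When $k<j$, the function $u_j$ is almost invariant at the scale of $\psi_k$. Since $\psi_k$ has sum zero, $u_j$ is almost orthogonal to $u_k$. Hence $\|\sum_ku_k\|_{L^2}=O(\sqrt K)$, and the sum of the $K$ differences is $O(\sqrt K)$.
\end{example}

\begin{example}[Two commuting transformations]\label{ex:two}
Now the functions that pair with $f_2$ are
\[u_k(y)=\sum_m\psi_k(m)\,h_k(T_2^{-m}y)f_1(T_1^mT_2^{-m}y),\]
and they need not be almost orthogonal. But if $n$ is small compared with the scale of $\psi_j$, then shifting $m$ by $n$ gives
\[u_j(T_2^nx)\approx\sum_m\psi_j(m)\,h_j(T_2^{-m}x)f_1(T_1^nT_1^mT_2^{-m}x).\]
On the right, $n$ occurs only in a power of $T_1$. So $\int u_ku_j$ is controlled by fluctuations of \emph{ordinary} ergodic averages of the functions $f_1\cdot(f_1\circ T_1^mT_2^{-m})$. These functions do not depend on $k$, so Example \ref{ex:one} gives $\sum_{k<j}\int u_ku_j=O(\sqrt K)$. Therefore $\|\sum_k u_k\|_{L^2}^2=O(K^{3/2})$, and the sum of the $K$ differences is $O(K^{3/4})$.
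\end{example}

\begin{example}[Scales depending on the point]
Suppose each point chooses its own scales from a list of length $R$. A given large scale may then be chosen only on a set of measure about $1/R$. That set might lie exactly where the simpler averages of Example \ref{ex:two} fluctuate most. So we need an inductive hypothesis that survives integration against a probability density as large as $R$. We will see that this costs only a power of $\log R$. Up to time $M$ there are about $\log M$ essentially different scales, which explains the $\log\log M$ in Theorem \ref{thm:point}.
\end{example}

\section{Counting Fluctuations}\label{sec:main}

\subsection{Reductions}

Let $\Gamma$ be a group with identity $e$, and let $G$ be a group of transformations of $X$. For Theorem \ref{thm:norm} we need only $\Gamma=\mathbb{Z}$. Maps $\Gamma\to G$ are multiplied and inverted pointwise, and $\one$ is the map with constant value the identity.

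\begin{definition}
A \emph{system} is a finite set $\cS$ of maps $g:\Gamma\to G$ with $g(e)=1$, such that $\one\in\cS$. Given a \emph{pivot} $p\in\cS\setminus\{\one\}$, an element $m\in\Gamma$, and $g\in\cS\setminus\{p\}$, put
\[q_g=gp^{-1},\qquad g^{p,m}(n)=q_g(m)^{-1}q_g(nm)\,p(n).\]
The corresponding \emph{reduction} of $\cS$ is the system
\[\cS^{p,m}=\{g,\ g^{p,m}\mid g\in\cS\setminus\{p\}\}.\]
We define \emph{complexity} recursively:
\begin{itemize}
\item $\cS$ has complexity at most $0$ if $\cS=\{\one\}$;
\item $\cS$ has complexity at most $c+1$ if it has complexity at most $c$, or if there is a pivot $p$ such that every $\cS^{p,m}$ has complexity at most $c$.
\end{itemize}
\end{definition}

This is Walsh's definition with the constant factors normalized away. It describes a game: at each move we choose a pivot, an opponent chooses $m$, and we try to reach $\{\one\}$ within $c$ moves.

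\subsection{Complexity}

Walsh showed that polynomial systems have bounded complexity. Since our normalization differs from his, we include a proof.

Let $\Gamma=\mathbb{Z}$, and fix a filtration $G=G_0\supseteq\cdots\supseteq G_\sigma=\{1\}$. Let $\cP_t$ be the set of polynomial sequences for the shifted filtration $G_t\supseteq G_{t+1}\supseteq\cdots$. By Theorem \ref{thm:LL},
\[\cP_0\supseteq\cP_1\supseteq\cdots\supseteq\cP_\sigma=\{\one\}\]
is a chain of groups. A \emph{$t$-ball} is a coset $\cP_tg$ with $g\in\cP_0$.

\begin{lemma}\label{lem:ball}
Let $\cS\subseteq\cP_0$ be a system. If $g$ and the pivot $p$ lie in the same $t$-ball, then $g^{p,m}$ and $g$ lie in the same $(t+1)$-ball.
\end{lemma}
\begin{proof}
We have $q_g\in\cP_t$, so $\partial_mq_g\in\cP_{t+1}$. Since $q_g(0)=1$, we get $q_g(m)=\partial_mq_g(0)\in G_{t+1}$. Thus the constant sequence with value $q_g(m)$ is also in $\cP_{t+1}$. Finally, $g^{p,m}g^{-1}=q_g(m)^{-1}\partial_mq_g$.
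\end{proof}

In particular, reductions stay inside $\cP_0$.

\begin{lemma}\label{lem:complexity}
The complexity of a system $\cS\subseteq\cP_0$ is bounded in terms of $|\cS|$ and $\sigma$.
\end{lemma}
\begin{proof}
We prove the following by downward induction on $t$.
\begin{quote}
Let $B$ be a $t$-ball and $b\in\cS\cap B$, where $b=\one$ if $\one\in B$. Using only pivots in $B\setminus\{b\}$, we can reach a system that meets $B$ only in $b$. The number of moves is bounded in terms of $|\cS|$ and $\sigma-t$.
\end{quote}
The lemma is the case $t=0$. When $t=\sigma$, the ball is a single point and there is nothing to prove.

Let $t<\sigma$, and consider any move with pivot $p\in B$. If $g\in B$, then $g^{p,m}$ lies in the $(t+1)$-ball of $g$, by Lemma \ref{lem:ball}. If $g\notin B$, let $t'<t$ be largest such that $g$ and $p$ share a $t'$-ball. Then $g^{p,m}$ lies in the $(t'+1)$-ball of $g$, which is disjoint from $B$. Hence a $(t+1)$-ball inside $B$ is occupied after the move only if it contained an element other than $p$ before the move.

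At most $|\cS|$ of the $(t+1)$-balls inside $B$ are occupied at the start. Take those not containing $b$ one at a time. Such a ball does not contain $\one$. By the inductive hypothesis we can leave it with just one element, and pivoting on that element then empties it permanently. Finally, apply the inductive hypothesis to the $(t+1)$-ball containing $b$.

There are at most $|\cS|$ rounds. The length of each is bounded in terms of the size of the system when it begins, and each move at most doubles that size. So the total number of moves is bounded as claimed.
\end{proof}

\subsection{Fluctuations in Norm}

We return to a general $\Gamma$. The next definition says that each kernel has cancellation and is almost invariant at the scales of the earlier ones.

\begin{definition}
Finitely supported functions $\psi_1,\ldots,\psi_K:\Gamma\to\mathbb{R}$ are \emph{ascending} if, for every $j$, we have $\sum_n\psi_j(n)=0$, $\|\psi_j\|_{\ell^1}\leq2$, and
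\begin{equation}\label{eq:ascending}
\sum_{k<j}\sum_n|\psi_k(n)|\sum_m|\psi_j(nm)-\psi_j(m)|\leq8.
\end{equation}
\end{definition}

Any initial segment of an ascending sequence is ascending.

\begin{theorem}\label{thm:abstract}
Let $\cS$ be a system of complexity at most $c$, let $f_g$ be $1$-bounded for each $g\in\cS$, and let $\psi_1,\ldots,\psi_K$ be ascending. Put
\[\Lambda_k(x)=\sum_n\psi_k(n)\prod_{g\in\cS}f_g(g(n)x).\]
Then $\sum_k\|\Lambda_k\|_{L^1}\leq7K^{1-2^{-c}}$.
\end{theorem}
\begin{proof}
We use induction on $c$. If $\cS=\{\one\}$, then $\Lambda_k=f_\one\sum_n\psi_k(n)=0$. So we may suppose that $c\geq1$ and that there is a pivot $p$ for which every $\cS^{p,m}$ has complexity at most $c-1$.

Let $h_k$ be the sign of $\Lambda_k$. Put $f_{\one,k}=h_kf_\one$, and put $f_{g,k}=f_g$ for $g\neq\one$. Define
\[u_k(y)=\sum_m\psi_k(m)\prod_{g\neq p}f_{g,k}(q_g(m)y),\]
so that $|u_k|\leq2$. For any bounded $\phi$, the substitution $y=p(n)x$ in the $n$th term gives
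\begin{equation}\label{eq:dual}
\int u_k\phi=\int h_k(x)\sum_n\psi_k(n)\,\phi(p(n)x)\prod_{g\neq p}f_g(g(n)x)\,d\mu(x).
\end{equation}
Taking $\phi=f_p$, we get $\int u_kf_p=\|\Lambda_k\|_{L^1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\Bigl(\sum_k\|\Lambda_k\|_{L^1}\Bigr)^2\leq\int\Bigl(\sum_ku_k\Bigr)^2\leq4K+2\sum_j\sum_{k<j}\int u_ku_j.
\end{equation}

Fix $j$. Replacing $m$ by $nm$ in the definition of $u_j$ gives
\[u_j(p(n)x)=\sum_m\psi_j(nm)\prod_{g\neq p}\bigl(f_{g,j}\circ q_g(m)\bigr)(g^{p,m}(n)x).\]
Insert this in \eqref{eq:dual} with $\phi=u_j$, and sum over $k<j$. By \eqref{eq:ascending}, changing $\psi_j(nm)$ to $\psi_j(m)$ alters the total by at most $8$. Therefore
\[\sum_{k<j}\int u_ku_j\leq8+\sum_m|\psi_j(m)|\sum_{k<j}\|\Lambda^{j,m}_k\|_{L^1},\]
where
\[\Lambda_k^{j,m}(x)=\sum_n\psi_k(n)\prod_{g\neq p}f_g(g(n)x)\,\bigl(f_{g,j}\circ q_g(m)\bigr)(g^{p,m}(n)x).\]

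The functions in this product are $1$-bounded and do not depend on $k$. After multiplying together those attached to equal maps, we may apply the inductive hypothesis to $\cS^{p,m}$. It gives $\sum_{k<j}\|\Lambda^{j,m}_k\|_{L^1}\leq7K^{1-2^{1-c}}$. So the right side of \eqref{eq:CS} is at most
\[4K+2K\bigl(8+14K^{1-2^{1-c}}\bigr)\leq48K^{2-2^{1-c}}.\]
Taking square roots completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
We may assume $D\geq1$. Let $G=\gamma_1\supseteq\gamma_2\supseteq\cdots$ be the lower central series. Put $G_0=G$, and put $G_i=\gamma_{\lceil i/D\rceil}$ for $i\geq1$. This is a filtration with $G_{sD+1}=\{1\}$. Each sequence $T_j^{p_{i,j}(n)}$ lies in $\cP_0$, and hence so does each $g_i$.

Replacing $g_i$ by $g_i(0)^{-1}g_i$ and $f_i$ by $f_i\circ g_i(0)$, we may assume $g_i(0)=1$. Then $\cS=\{\one,g_1,\ldots,g_d\}$ is a system. By Lemma \ref{lem:complexity}, its complexity is at most some $c=c(d,s,D)$. For $g\in\cS$, let $f_g$ be the product of the $f_i$ with $g_i=g$, an empty product being $1$.

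Let $\psi_k=\chi_{N'_k}-\chi_{N_k}$. This is supported in $[1,N'_k]$, so by \eqref{eq:chi} the left side of \eqref{eq:ascending} is at most
\[\sum_{k<j}\frac{2(N'_k-N_k)}{N'_k}\cdot\frac{4N'_k}{N_j}=\frac{8}{N_j}\sum_{k<j}(N'_k-N_k)\leq8.\]
Thus Theorem \ref{thm:abstract} applies and gives the stated inequality.

If there are $K$ $\epsilon$-fluctuations in $L^1$, then $K\epsilon\leq7K^{1-2^{-c}}$, so $K\leq(7/\epsilon)^{2^c}$. The bound in $L^2$ follows because $\|h\|^2_{L^2}\leq2\|h\|_{L^1}$ whenever $|h|\leq2$.
\end{proof}

\subsection{Weights}

For the rest of this section the $T_i$ commute and $g_i(n)=T_i^n$. Fix $0<\delta\leq1$, an integer $K\geq1$, and scales $N_1<\cdots<N_R$ with $N_{k+1}\geq(1+\delta)N_k$. For a real sequence $a=(a_1,\ldots,a_R)$, let
\[V_K(a)=\max\sum_{i=1}^K|a_{k'_i}-a_{k_i}|,\]
where the maximum is over $1\leq k_1\leq k'_1\leq\cdots\leq k_K\leq k'_K\leq R$.

We need two lemmas about sequences of numbers. The first turns $V_K$ into a linear expression.

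\begin{lemma}\label{lem:linear}
For every $a$ there are integers $c_1,\ldots,c_R$ such that:
\begin{enumerate}
\item $\sum_kc_ka_k=V_K(a)$;
\item $|c_k|\leq2$ for all $k$, and $\sum_k|c_k|\leq2K$;
\item if $J\leq R$, $0\leq\omega_1\leq\cdots\leq\omega_J$, and $b$ is a sequence with $|b_k|\leq1$, then
\[\Bigl|\sum_{k\leq J}\omega_kc_kb_k\Bigr|\leq\omega_J\,(V_K(b)+2).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose pairs $(k_i,k'_i)$ attaining the maximum, and discard those with $k_i=k'_i$. Define $c_k$ by requiring that $\sum_kc_kb_k=\sum_i\pm(b_{k'_i}-b_{k_i})$ for all $b$, where the $i$th sign is that of $a_{k'_i}-a_{k_i}$. Then (1) and (2) hold.

Now restrict this sum to an interval of indices. The pairs with both ends in the interval contribute at most $V_K(b)$ in absolute value, and at most two pairs have exactly one end in it. So $|\sum_{k=l}^Jc_kb_k|\leq V_K(b)+2$ for all $l$. Part (3) follows from
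\[\sum_{k\leq J}\omega_kc_kb_k=\sum_{l\leq J}(\omega_l-\omega_{l-1})\sum_{k=l}^Jc_kb_k,\qquad\omega_0=0.\qedhere\]
\end{proof}

The second lemma replaces the expansion of the square in \eqref{eq:CS}. We divide the square by a weight, as in Bellman function arguments. The point is that the factor multiplying $u_k$, including its denominator, involves only much larger scales.

\begin{lemma}\label{lem:square}
Let $|u_k|\leq w_k\leq w$ for $1\leq k\leq R$, and let $B\geq1$ be an integer. Put
\[U_k=\sum_{j\geq k}u_j,\qquad W_k=1+\sum_{j\geq k}w_j,\]
so that $U_k=0$ and $W_k=1$ for $k>R$. Then $\sum_kw_k/W_k\leq\log W_1$, and
\[\frac{U_1^2}{W_1}\leq2\sum_{k=1}^Ru_k\frac{U_{k+B}}{W_{k+B}}+5wB\log W_1.\]
\end{lemma}
\begin{proof}
The first claim follows from
\[\frac{w_k}{W_k}=1-\frac{W_{k+1}}{W_k}\leq\log\frac{W_k}{W_{k+1}}.\]
For the second, $W_k\geq W_{k+1}$ gives
\[\frac{U_k^2}{W_k}-\frac{U_{k+1}^2}{W_{k+1}}\leq\frac{2u_kU_{k+1}+u_k^2}{W_k}.\]
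Let $\theta_k=(W_k-W_{k+B})/W_k$. Then $|u_k|/W_k\leq\theta_k$. Since $|U_{k+B}|\leq W_{k+B}$, we also have
\[\Bigl|\frac{U_{k+1}}{W_k}-\frac{U_{k+B}}{W_{k+B}}\Bigr|\leq\frac{|U_{k+1}-U_{k+B}|}{W_k}+\frac{|U_{k+B}|}{W_{k+B}}\theta_k\leq2\theta_k.\]
Hence
\[\frac{U_k^2}{W_k}-\frac{U_{k+1}^2}{W_{k+1}}\leq2u_k\frac{U_{k+B}}{W_{k+B}}+5w\theta_k.\]
Now sum over $k$, using $\sum_k\theta_k\leq\sum_k\log(W_k/W_{k+B})\leq B\log W_1$.
\end{proof}

\subsection{Fluctuations at a Point}

Write $V(x)=V_K(A_{N_1}(x),\ldots,A_{N_R}(x))$. We allow $d=0$, in which case $A_N=1$.

\begin{theorem}\label{thm:weighted}
There is an absolute constant $C_0$ such that, for all $d\geq0$, all $L\geq\max\{1,\log R\}$, and all functions $\nu$ with $0\leq\nu\leq e^L$ and $\int\nu\leq1$,
\[\int\nu V\leq C_0L^{3/2}K(\delta K)^{-2^{-d}}.\]
\end{theorem}
\begin{proof}
We use induction on $d$, for all $L$ and all $1$-bounded $f_i$ at once. We take $C_0\geq2$, and no implied constant below depends on $C_0$. When $d=0$ we have $V=0$. When $\delta K\leq1$ the claim follows from $V\leq2K$. So suppose that $d\geq1$ and $\delta K>1$, and put
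\[\beta=K(\delta K)^{-2^{1-d}}\geq1/\delta.\]
Write $T=T_d$, and let $B=\lceil6L/\delta\rceil$, so that $(1+\delta)^B\geq e^{3L}$.

\medskip
\emph{Step 1: the dual functions.} Apply Lemma \ref{lem:linear} at each point to get functions $c_k$ with $V=\sum_kc_kA_{N_k}$. There are only finitely many choices in that lemma, so the $c_k$ can be taken measurable. Define
\begin{align*}
u_k(y)&=\frac1{N_k}\sum_{m=1}^{N_k}(\nu c_k)(T^{-m}y)\prod_{i<d}f_i(T_i^mT^{-m}y),\\
w_k(y)&=\frac1{N_k}\sum_{m=1}^{N_k}(\nu|c_k|)(T^{-m}y).
\end{align*}
Define $U_k$ and $W_k$ from these as in Lemma \ref{lem:square}. For bounded $\phi$ we have
\begin{equation}\label{eq:dual2}
\int u_k\phi=\int(\nu c_k)(x)\,\frac1{N_k}\sum_{n=1}^{N_k}\phi(T^nx)\prod_{i<d}f_i(T_i^nx)\,d\mu(x).
\end{equation}
In particular, $\int\nu V=\int f_dU_1$.

Let $\nu^*$ be the maximal function of $\nu$ for $T^{-1}$. Then $|u_k|\leq w_k\leq2\nu^*\leq2e^L$. The maximal ergodic theorem gives
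\[\int\nu^*\leq1+\int_1^{e^L}\frac{d\lambda}\lambda\leq2L.\]
We also have $\int W_1\leq1+2K\leq3K$, and $\log W_1\leq\log(1+2Re^L)\leq4L$ everywhere.

Put $\phi_k=U_{k+B}/W_{k+B}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:square} with $w=2\nu^*$,
\begin{equation}\label{eq:CS2}
\Bigl(\int\nu V\Bigr)^2\leq3K\int\frac{U_1^2}{W_1}\leq6K\sum_k\int u_k\phi_k+O(KL^3/\delta).
\end{equation}

\medskip
\emph{Step 2: removing $T$.} Let $1\leq n\leq N_k$ and $j\geq k+B$. Shift $m$ by $n$ in the definitions of $w_j$ and $u_j$, and use \eqref{eq:chi}. We find that $w_j(T^nx)$ differs from $w_j(x)$, and $u_j(T^nx)$ differs from
\[\tilde u_j(x,n)=\frac1{N_j}\sum_{m=1}^{N_j}(\nu c_j)(T^{-m}x)\prod_{i<d}f_i(T_i^{m+n}T^{-m}x),\]
by at most $4e^LN_k/N_j\leq4e^{-2L}$.

Summing over the at most $R\leq e^L$ values of $j$, we see that these replacements change each of $U_{k+B}(T^nx)$ and $W_{k+B}(T^nx)$ by at most $4e^{-L}$. Since $|U_{k+B}|\leq W_{k+B}$ and $W_{k+B}\geq1$ everywhere,
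\[\Bigl|\phi_k(T^nx)-\frac1{W_{k+B}(x)}\sum_{j\geq k+B}\tilde u_j(x,n)\Bigr|\leq8e^{-L}.\]
Insert this in \eqref{eq:dual2} and sum over $k$. The total error is at most $2R\cdot8e^{-L}\leq16$.

To write the result, define averages for $d-1$ transformations by
\[A_N^{(m)}(x)=\frac1N\sum_{n=1}^N\prod_{i<d}f_i^{(m)}(T_i^nx),\qquad f_i^{(m)}=f_i\cdot(f_i\circ T_i^mT^{-m}).\]
Because the transformations commute, we obtain
\[\sum_k\int u_k\phi_k\leq16+\sum_{j}\frac1{N_j}\sum_{m=1}^{N_j}\int\nu\cdot\bigl((\nu c_j)\circ T^{-m}\bigr)\sum_{k\leq j-B}\frac{c_kA^{(m)}_{N_k}}{W_{k+B}}.\]

At each point, $1/W_{k+B}$ is nondecreasing in $k$, and it equals $1/W_j$ when $k=j-B$. So Lemma \ref{lem:linear}(3) applies to the innermost sum. Writing $V^{(m)}$ for the function $V$ formed from the averages $A^{(m)}_N$, we get
\begin{equation}\label{eq:reduced}
\sum_k\int u_k\phi_k\leq16+\sum_j\frac1{N_j}\sum_{m=1}^{N_j}\int\rho_{j,m}\,(V^{(m)}+2),
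\end{equation}
where
\[\rho_{j,m}=\frac{\nu\cdot((\nu|c_j|)\circ T^{-m})}{W_j}.\]

\medskip
\emph{Step 3: the inductive hypothesis.} The new weights satisfy $0\leq\rho_{j,m}\leq2e^{2L}$. By the first part of Lemma \ref{lem:square}, their total mass is
\[\sum_j\frac1{N_j}\sum_{m=1}^{N_j}\int\rho_{j,m}=\int\nu\sum_j\frac{w_j}{W_j}\leq4L.\]
The function $\rho_{j,m}/(e^{-L}+\int\rho_{j,m})$ has integral at most $1$ and is bounded by $2e^{3L}\leq e^{4L}$. The inductive hypothesis, with $4L$ in place of $L$, therefore gives
\[\int\rho_{j,m}V^{(m)}\leq\Bigl(e^{-L}+\int\rho_{j,m}\Bigr)\,8C_0L^{3/2}\beta.\]
Since $Re^{-L}\leq1$, the right side of \eqref{eq:reduced} is at most
\[16+5L(8C_0L^{3/2}\beta+2)=O(C_0L^{5/2}\beta).\]

Returning to \eqref{eq:CS2} and using $1/\delta\leq\beta$, we conclude that
\[\Bigl(\int\nu V\Bigr)^2=O(C_0L^3K\beta).\]
If $C_0$ is a sufficiently large absolute constant, this is at most $C_0^2L^3K\beta$. Since $\sqrt{K\beta}=K(\delta K)^{-2^{-d}}$, the induction is complete.
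\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Let $\delta=\epsilon/8$, $N_1=1$, and $N_{k+1}=\lceil(1+\delta)N_k\rceil$. Let $N_R$ be the last of these that is at most $M$, so that $R\leq17\epsilon^{-1}\log M$. If $N_k\leq N<N_{k+1}$, then $N<(1+\delta)N_k$, and so $|A_N-A_{N_k}|\leq\epsilon/4$ by \eqref{eq:chi}. Rounding indices down therefore shows that $V\geq K\epsilon/2$ on the set $Y=\{x\mid J^M_\epsilon(x)\geq K\}$.

Suppose $\mu(Y)>e^{-t}$. Apply Theorem \ref{thm:weighted} with $\nu=1_Y/\mu(Y)$ and $L=t+\log(17/\epsilon)$. This gives
\[\epsilon/2\leq C_0L^{3/2}(\delta K)^{-2^{-d}}.\]
Since $t\geq1$, we have $L^{3/2}=O(t^{3/2}\epsilon^{-1/2})$. As $2^d\geq2$, it follows that
\[K\leq\frac8\epsilon\Bigl(\frac{2C_0L^{3/2}}\epsilon\Bigr)^{2^d}\leq\Bigl(\frac{Ct}\epsilon\Bigr)^{2^{d+1}}\]
for an absolute constant $C$. Taking $K$ to be the least integer exceeding this last quantity, we conclude that $\mu(Y)\leq e^{-t}$.
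\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Metastability}

In the bounded semantics of \cite{Towsner}, convergence is challenged by a tolerance together with a function $F$, and the challenge is answered by a number. For Walsh's theorem, that number can be found by iterating $F$ polynomially many times.

\begin{cor}
In the setting of Theorem \ref{thm:norm}, let $\epsilon>0$ and $F:\mathbb{N}\to\mathbb{N}$. Put $m_0=1$ and $m_{k+1}=\max\{m_k,F(m_k)\}$. Then there is a $k\leq(14/\epsilon^2)^{2^c}$ such that $\|A_N-A_{N'}\|_{L^2}<\epsilon$ for all $N,N'\in[m_k,m_{k+1}]$.
\end{cor}
\begin{proof}
Otherwise each of these intervals contributes an $\epsilon$-fluctuation, and there are more than $(14/\epsilon^2)^{2^c}$ of them.
\end{proof}

\subsection{Variation}

The \emph{$r$-variation} of a sequence $a_N$ is the supremum of
\[\Bigl(\sum_k\|a_{N_{k+1}}-a_{N_k}\|^r\Bigr)^{1/r}\]
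over increasing sequences of indices. Suppose all $\|a_N\|\leq1$, and let $J_\epsilon$ be the number of $\epsilon$-fluctuations. Grouping the differences by size bounds the $r$th power of the $r$-variation by
\begin{equation}\label{eq:var}
\sum_{l\geq0}2^{(1-l)r}J_{2^{-l}}.
\end{equation}

\begin{cor}
In the setting of Theorem \ref{thm:norm}, for $r>2^{c+1}$, the $r$-variation of $(A_N)_{N\geq1}$ in $L^2$ is at most a constant depending only on $r$ and $c$.
\end{cor}
\begin{proof}
Insert $J_{2^{-l}}\leq(14\cdot4^l)^{2^c}$ in \eqref{eq:var}.
\end{proof}

\begin{cor}
In the setting of Theorem \ref{thm:point}, let $r>2^{d+1}$. For almost every $x$ and all sufficiently large $M$, the $r$-variation of $A_1(x),\ldots,A_M(x)$ is at most $O_{r,d}((\log\log M)^{2^{d+1}/r})$.
\end{cor}
\begin{proof}
Let $t\geq2$ be an integer and let $M_t=\lfloor\exp(e^t)\rfloor$. Apply Theorem \ref{thm:point} with $\epsilon=2^{-l}$ and with $t+l+1$ in place of $t$, for every $l\geq0$. Outside a set of measure at most $e^{-t}$, we get
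\[J^{M_t}_{2^{-l}}\leq\bigl(C(t+l+1)2^l\bigr)^{2^{d+1}}\quad\text{for all }l.\]
Then \eqref{eq:var} is $O_{r,d}(t^{2^{d+1}})$. By the Borel--Cantelli lemma, at almost every point this holds for all large $t$. For general $M$, use the least $t$ with $M\leq M_t$.
\end{proof}

\subsection{Singular Sums}

With $g_i$ and $f_i$ as in \eqref{eq:walsh}, let
\[H_M(x)=\sum_{0<|n|\leq M}\frac1n\prod_{i=1}^df_i(g_i(n)x).\]
The trivial bound is $O(\log M)$. A power saving for the simplex Hilbert transform, which corresponds to linear iterates of commuting transformations, was proved by Durcik, Kova\v{c} and Thiele \cite{DKT}. We obtain one for all polynomial nilpotent iterates.

\begin{cor}
With $c$ as in Theorem \ref{thm:norm},
\[\Bigl\|\max_{M<2^K}|H_M|\Bigr\|_{L^1}\leq7K^{1-2^{-c}}+2.\]
\end{cor}
\begin{proof}
Let $\psi_k(n)=1/n$ for $2^{k-1}\leq|n|<2^k$, and let $\psi_k(n)=0$ otherwise. Then $\psi_k$ has sum zero and $\|\psi_k\|_{\ell^1}\leq2$. Moreover,
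\[\sum_m|\psi_j(n+m)-\psi_j(m)|\leq2^{3-j}|n|,\qquad\sum_{k<j}\sum_n|n\psi_k(n)|\leq2^j.\]
So these kernels are ascending. Apply Theorem \ref{thm:abstract} to the system used in the proof of Theorem \ref{thm:norm}, and note that $|H_M|\leq2+\sum_{k\leq K}|\Lambda_k|$ for $M<2^K$.
\end{proof}

\subsection{Amenable Groups}

Let $T_1,\ldots,T_d$ be commuting actions of a group $\Gamma$, and put $g_i(n)=T_1^n\cdots T_i^n$. For a finite nonempty $\Phi\subseteq\Gamma$, let
\[A_\Phi(x)=\frac1{|\Phi|}\sum_{n\in\Phi}\prod_{i=1}^df_i(g_i(n)x).\]
Zorin-Kranich \cite{ZK} proved that these averages converge in norm along F\o lner sequences. His theorem also has a polynomial form.

\begin{cor}
Let $\Phi_1,\Phi'_1,\ldots,\Phi_K,\Phi'_K$ be finite nonempty subsets of $\Gamma$. Suppose that $|n\Phi\,\triangle\,\Phi|\leq|\Phi|/K$ whenever $k<j$, $n\in\Phi_k\cup\Phi'_k$, and $\Phi\in\{\Phi_j,\Phi'_j\}$. Then, for $1$-bounded $f_i$,
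\[\sum_{k=1}^K\|A_{\Phi'_k}-A_{\Phi_k}\|_{L^1}\leq7K^{1-2^{-d}}.\]
\end{cor}
\begin{proof}
Put $g_0=\one$. With pivot $p=g_d$ and $g=g_i$ for $i<d$, we have $q_g(n)=(T_{i+1}^n\cdots T_d^n)^{-1}$. Hence $q_g(nm)=q_g(m)q_g(n)$, and so $g^{p,m}=g$. Thus this reduction simply deletes $g_d$. By induction on $d$, the system $\{g_0,\ldots,g_d\}$ has complexity at most $d$.

The kernels $\psi_k=1_{\Phi'_k}/|\Phi'_k|-1_{\Phi_k}/|\Phi_k|$ are ascending, because the left side of \eqref{eq:ascending} is at most $K\cdot2\cdot2/K=4$. Now apply Theorem \ref{thm:abstract}.
\end{proof}

\subsection{Remaining Problems}

Our exponents are unlikely to be sharp, and the value of $c$ supplied by Lemma \ref{lem:complexity} is very large. The dependence on $M$ in Theorem \ref{thm:point} comes from the number of scales among which a point may choose. Removing it would prove almost everywhere convergence for all commuting transformations.

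The restriction to linear iterates in that theorem enters in Step 2 of the proof of Theorem \ref{thm:weighted}. There we use that the weight $W_{k+B}$ is almost constant along short pieces of an orbit, and this fails for polynomial orbits.

\begin{question}
For the general averages \eqref{eq:walsh}, is $J^M_\epsilon(x)$ at most a power of $\epsilon^{-1}\log\log M$, for almost every $x$ and all large $M$?
\end{question}

\end{document}
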